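# KPZ universality and the true size of the valleys for the nonlinear stochastic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_tu=\frac12\partial_x^2u+\sigma(u)\xi$ on $\mathbb R$, where $\sigma(z)\asymp z$. We prove that the valley around the origin has length $e^{\kappa t+o(t)}$ for a constant $\kappa>0$. The best previous lower bound was $e^{ct^{1/3}}$. Under a weak regularity assumption on $\sigma$ at $0$, we prove that $\log u$ converges to the KPZ fixed point, and in particular has Tracy–Widom fluctuations. When $\sigma(z)/z$ has limits at $0$ and $\infty$, we determine all moment Lyapunov exponents and the extremes of $u$ over exponentially long intervals, in terms of these two limits and $\kappa$. This answers a question of Joseph, Khoshnevisan and Mueller.

## 1. Introduction

Let $\xi$ be space-time white noise and consider
$$\partial_tu=\tfrac12\partial_x^2u+\sigma(u)\xi,\qquad t>0,\ x\in\mathbb R. \tag{1.1}$$
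Throughout, $\sigma$ is Lipschitz on $[0,\infty)$, and there are constants $0<\ell\le\Lambda$ with
$$\ell z\le\sigma(z)\le\Lambda z\qquad(z\ge0).\tag{1.2}$$
Up to the sign of $\sigma$, this is the setting of Khoshnevisan, Kim and Mueller [KKM].

Write $u^f$ for the solution started from $f$, and $u=u^1$. When $\sigma(z)=\lambda z$, the equation is the parabolic Anderson model (PAM), and we write $Z^f_\lambda$ and $Z_\lambda=Z_\lambda^1$. All of these are driven by the same noise. For $h>0$, the half-length of the valley around the origin is
$$L_h(t)=\sup\Big\{r\ge0:\ \sup_{|x|\le r}u(t,x)\le h\Big\},\qquad \sup\varnothing=0.$$

### Previous results

For general $\sigma$, [KKM] proved that almost surely, for large $t$,
$$\sup_{|x|\le\exp(c t^{1/3})}u(t,x)\le\exp(-c't^{1/3}).$$
They proved the same decay for $\sup_xu^f(t,x)$ when $f$ has subgaussian tails. The exponent $1/3$ comes from [CCKK]. Exponential decay was known on the torus [KKMS].

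In the other direction, [KKM] deduced from [KKX] that $\liminf t^{-1}\log L_h(t)<\infty$. Their arXiv version raises the possibility that this limit inferior is $0$ for the PAM. They also ask whether the supremum of $u$ over a valley is much larger than its smallest or typical value there.

For general $\sigma$, moment growth rates were known up to constant factors [FK, JKM]. Joseph, Khoshnevisan and Mueller [JKM, §2] asked whether $\lim t^{-1}\log \mathbb Eu(t,0)^k$ exists for some integer $k\ge2$ when $\sigma(z)/z$ converges at infinity.

Much more is known for the PAM, which is exactly solvable. This includes Tracy–Widom fluctuations [ACQ], convergence to the KPZ fixed point [QS, V, W], moment exponents [C, DT, GL], lower tails [CG], and the dimension of the deep valleys [GY].

### New results

Put
$$g(p)=\frac{\max(p,0)^3-p}{24},\qquad p_*=\frac1{\sqrt3},\qquad c_*=-\min g=-g(p_*)=\frac1{36\sqrt3}.$$
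When the limits exist, put $\lambda_0=\lim_{z\downarrow0}\sigma(z)/z$ and $\lambda_\infty=\lim_{z\to\infty}\sigma(z)/z$. Let $\mathsf p_t$ be the heat kernel and $P_t$ the heat semigroup.

The first theorem needs only the standing assumptions.

**Theorem A (valleys).** The limit $\kappa=-\lim_{t\to\infty}t^{-1}\log \mathbb E[u(t,0)\wedge1]$ exists, and $c_*\ell^4\le\kappa\le c_*\Lambda^4$. Almost surely, for every $h>0$,
$$\lim_{t\to\infty}\frac{\log L_h(t)}t=\kappa .$$
For $0\le b<\kappa$, almost surely $\sup_{|x|\le e^{bt}}u(t,x)\le e^{-(\kappa-b)t+o(t)}$.

Let $\mathcal L$ be the directed landscape [DOV]. The KPZ fixed point [MQR] started from $\mathfrak h_0$ is
$$\mathfrak h(t,x)=\sup_y\{\mathfrak h_0(y)+\mathcal L(0,y;t,x)\}.$$

**Theorem B (KPZ universality).** Suppose that, for some $\alpha\in(0,1]$,
$$\sigma(z)/z=\lambda_0+O(|\log z|^{-\alpha})\qquad(z\downarrow0).\tag{1.3}$$

(i) Fix $K,\varepsilon>0$. For each continuous $f$ with $0\le f\le K$ there is a finite random time $\tau_f$ such that
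$$|\log u^f(t,x)-\log Z^f_{\lambda_0}(t,x)|\le t^{1-\alpha+\varepsilon}$$
whenever $t\ge\tau_f$, $|x|\le t$ and $P_tf(x)\ge e^{-t^2}$. The laws of the $\tau_f$ form a tight family.

(ii) Suppose $\alpha>2/3$. Let $\mathfrak h_0:\mathbb R\to(-\infty,0]$ be continuous, and put $f_T(y)=\exp\{(T/2)^{1/3}\mathfrak h_0(2^{-1/3}T^{-2/3}\lambda_0^2y)\}$. Then, as $T\to\infty$,
$$\Big(\frac2T\Big)^{1/3}\Big[\log u^{f_T}\big(\lambda_0^{-4}Tt,\ 2^{1/3}\lambda_0^{-2}T^{2/3}x\big)+\frac{Tt}{24}\Big]\Longrightarrow\mathfrak h(t,x),$$
locally uniformly on $(0,\infty)\times\mathbb R$. Moreover, for any compactly supported $f\not\equiv0$,
$$\frac{\log u(t,0)+\lambda_0^4t/24}{\frac12(\lambda_0^4t)^{1/3}}\Longrightarrow \mathrm{TW}_{\rm GOE},\qquad \frac{\log u^f(t,0)+\lambda_0^4t/24}{(\lambda_0^4t/2)^{1/3}}\Longrightarrow \mathrm{TW}_{\rm GUE}.$$

Condition (1.3) holds with $\alpha=1$ whenever $\sigma'$ is Hölder near $0$. The nonlinearity is fixed, and no parameter is assumed small. The threshold $2/3$ cannot be lowered (§6).

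**Theorem C (exact exponents).**

(i) If $\lambda_0$ exists, then $\kappa\le c_*\lambda_0^4$, and for each $b\ge0$, almost surely,
$$\lim_{t\to\infty}\frac{\log u(t,0)}t=\lim_{t\to\infty}\frac1t\log\inf_{|x|\le e^{bt}}u(t,x)=-\frac{\lambda_0^4}{24}.$$
If $f\not\equiv0$ decays faster than every power, then $t^{-1}\log\sup_xu^f(t,x)$ has the same almost sure limit.

(ii) If $\lambda_\infty$ exists, then $\kappa\le c_*\lambda_\infty^4$, and $t^{-1}\log \mathbb Eu(t,0)^p\to\lambda_\infty^4(p^3-p)/24$ for every real $p\ge1$.

(iii) If both limits exist, then for every real $p$,
$$\lim_{t\to\infty}\frac{\log \mathbb Eu(t,0)^p}t=\gamma(p):=\begin{cases}\max\{\lambda_0^4g(p),-\kappa\},&p\le p_*,\\ \max\{\lambda_\infty^4g(p),-\kappa\},&p\ge p_*.\end{cases}$$
For $y>-\lambda_0^4/24$,
$$\lim_{t\to\infty}t^{-1}\log \mathbb P(u(t,0)\ge e^{yt})=-I(y),\qquad I(y):=\sup_{p>0}\{py-\gamma(p)\}.$$
For each $b\ge0$, almost surely,
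$$\lim_{t\to\infty}\frac1t\log\sup_{|x|\le e^{bt}}u(t,x)=\Phi(b):=\inf_{p>0}\frac{b+\gamma(p)}p .$$

Part (ii) answers the question of [JKM] for the Laplacian, under (1.2). Since $\Phi(b)>-\lambda_0^4/24$ for $b>0$, parts (i) and (iii) answer the question of [KKM]: over an exponentially long stretch of the valley, the supremum is exponentially larger than the smallest and typical values.

If $\sigma(z)/z$ is monotone, for instance if $\sigma$ is convex or concave, we may take $\ell=\min(\lambda_0,\lambda_\infty)$. Then every exponent is explicit, with
$$\kappa=\frac{\min(\lambda_0,\lambda_\infty)^4}{36\sqrt3}.$$
In particular $\kappa=1/(36\sqrt3)$ for $\sigma(z)=z$. In general, $\lambda_0$ and $\lambda_\infty$ do not determine $\kappa$ (§6).

### Method

Following [KKM], we view (1.1) as a linear equation with the predictable coefficient $\sigma(u)/u$. A rotation of the noise then exhibits the PAM as a conditional expectation of $u$, which gives exponential decay. This is in the spirit of the comparison theorems of [Ha, CFG, JKM, CK]. One-point exponential decay alone could also be obtained by combining [CK] with [GL].

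Theorem B follows from a pathwise comparison of Green functions. The constant $\kappa$ is the cost per unit time of keeping one bump at height $1$, and it is constructed by supermultiplicativity. Theorem C says that an optimal bump either stays at that height or evolves in one of the two linear regimes. Exact solvability enters only through the facts about the PAM quoted in §2.2.

## 2. Linear equations with predictable coefficients

Initial data are nonnegative, continuous and of at most polynomial growth. We use the following standard facts [M, S]. Equation (1.1) has a unique continuous solution, which stays in this class and has the Markov property. It is strictly positive for $t>0$ if $f\not\equiv0$. Also $\mathbb Eu^f(t)=P_tf$, and $f\le f'$ implies $u^f\le u^{f'}$ (comparison).

We write $\|\cdot\|_k$ for the $L^k(\mathbb P)$ norm and $D_z=[z-1,z+1]$. A quantity depending on $t$ is *negligible* if it is $O(e^{-At})$ for every $A$.

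### 2.1 Green functions

Call a predictable field $a(t,x)$ *admissible* if $\ell\le a\le\Lambda$. Let $v^a$ solve
$$\partial_tv=\tfrac12\partial_x^2v+av\xi .$$
Thus $u^f=v^a$ for $a=\sigma(u^f)/u^f$, with $a=\ell$ where $u^f=0$. Let $G^a(s,y;t,x)$ be the solution started from $\delta_y$ at time $s$, and put
$$R^a_s(y;t,x)=G^a(s,y;s+t,x)/\mathsf p_t(x-y).$$
For $s=0$, the mild equation reads
$$R(y;t,x)=1+\int_0^t\!\!\int \mathsf q^{y;t,x}(r,z)\,a(r,z)R(y;r,z)\,\xi(dr\,dz).\tag{2.1}$$
Here $\mathsf q^{y;t,x}(r,z)=\mathsf p_\nu(z-m)$ is the Brownian bridge density, with $\nu=r(t-r)/t$ and $m=y+r(x-y)/t$.

We have $\int\mathsf q^2dz=(4\pi\nu)^{-1/2}$ and $\int_0^t\nu^{-3/4}dr\le Ct^{1/4}$. Hölder's and Gronwall's inequalities therefore give, for bounded $\varphi\ge0$ on $(0,T]$,
$$\varphi(t)\le A+C\int_0^t\nu^{-1/2}\varphi(r)\,dr\ \text{ for all }t\le T\quad\Longrightarrow\quad\varphi\le C'A.\tag{2.2}$$
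Picard iteration and the Burkholder–Davis–Gundy (BDG) inequality give a unique solution of (2.1) with $\|R\|_k\le C(k,T,\Lambda)$ for $t\le T$. By stochastic Fubini and uniqueness,
$$v^a(t,x)=\int G^a(s,y;t,x)\,v^a(s,y)\,dy.\tag{2.3}$$
In particular, if $v^a(0)=f$, then
$$\|v^a(t,x)\|_k\le C(k,T,\Lambda)\,P_tf(x)\qquad(t\le T).\tag{2.4}$$

### 2.2 Known facts about the PAM

Let $a\equiv\lambda>0$. The scaling $(t,x)\mapsto(\lambda^4t,\lambda^2x)$ reduces the following statements to $\lambda=1$.

**(F1)** [AJRS] $G^\lambda$ satisfies the Chapman–Kolmogorov identity. For fixed $s$ and $t$, the field $(y,x)\mapsto R_s^\lambda(y;t,x)$ is independent of $\mathcal F_s$. Its law does not depend on $s$, and is invariant under separate translations of $x$ and $y$.

**(F2)** For every real $p$, $t^{-1}\log \mathbb EG^\lambda(0,0;t,0)^p\to\lambda^4g(p)$. Negative moments are locally bounded in $t\ge1$.

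For $p>0$ this is [DT, Theorem 1.1]. For $p<0$, the upper bounds follow by integrating
$$\mathbb P\big(\log G^\lambda(0,0;t,0)+\lambda^4t/24\le-st^{1/3}\big)\le Ce^{-cs^{5/2}}\qquad(s\ge0,\ t\ge1),$$
which is a consequence of [CG, Theorem 1.1]. The lower bound follows from $\mathbb EX^p\ge(\mathbb EX^r)^{p/r}$ with $r\downarrow0$.

**(F3)** [GL, Theorem 1.1] For $p>0$, $t^{-1}\log \mathbb EZ_\lambda(t,0)^p\to\lambda^4g(p)$. Also $t^{-1}\log \mathbb P(Z_\lambda(t,0)\ge1)\to-c_*\lambda^4$.

**(F4)** [W] Under the scaling of Theorem B(ii), $\log G^\lambda$ converges in law, locally uniformly, to $\mathcal L$. Likewise $\log Z_\lambda^{f_T}$ converges to $\mathfrak h$, for continuous $\mathfrak h_0\le C(1+|x|)$.

We also recall that $\mathcal L(0,0;1,0)\sim\mathrm{TW}_{\rm GUE}$ and $\sup_y\mathcal L(0,y;1,0)\sim2^{-2/3}\mathrm{TW}_{\rm GOE}$ [DOV, J, CQR].

### 2.3 A projection principle

**Lemma 1.** Let $a$ be admissible, and start $v^a$ from a deterministic function or a Dirac mass. On an extension of the probability space there are a $\sigma$-field $\mathcal A$ and PAM solutions $\tilde Z_\ell,\tilde Z_\Lambda$, with the same initial datum as $v^a$, such that
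$$\tilde Z_\ell=\mathbb E[v^a\mid\mathcal A],\qquad v^a=\mathbb E[\tilde Z_\Lambda\mid\mathcal F_\infty].$$
Consequently, if $\phi$ is convex and $X(v)$ is $v(t,x)$ or $(P_rv(t))(x)$, then
$$\mathbb E\phi(X(\tilde Z_\ell))\le \mathbb E\phi(X(v^a))\le \mathbb E\phi(X(\tilde Z_\Lambda)).$$

*Proof.* Adjoin a white noise $\xi'$ independent of $\mathcal F_\infty$, and let $(\mathcal G_t)$ be the enlarged filtration. Suppose that two $(\mathcal G_t)$-white noises $\zeta,\zeta'$ and a subfiltration $(\mathcal A_t)$ satisfy these conditions:

- $\zeta$ is adapted to $(\mathcal A_t)$;
- the increments of $\zeta'$ after time $s$ are independent of $\mathcal G_s\vee\mathcal A_\infty$;
- $\mathbb E[\,\cdot\mid\mathcal A_\infty]=\mathbb E[\,\cdot\mid\mathcal A_s]$ on $L^2(\mathcal G_s)$.

Then, for square-integrable predictable $F$,
$$\mathbb E\Big[\int F\,d\zeta\,\Big|\,\mathcal A_\infty\Big]=\int \mathbb E[F(s,\cdot)\mid\mathcal A_s]\,d\zeta,\qquad \mathbb E\Big[\int F\,d\zeta'\,\Big|\,\mathcal A_\infty\Big]=0.\tag{2.5}$$
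This is immediate for elementary $F$, and extends by the Itô isometry.

For the first identity, put $\theta=\ell/a$ and
$$\zeta=\theta\xi+\sqrt{1-\theta^2}\,\xi',\qquad\zeta'=\sqrt{1-\theta^2}\,\xi-\theta\xi'.$$
By Lévy's characterization, $(\zeta,\zeta')$ is a pair of independent $(\mathcal G_t)$-white noises. The three conditions therefore hold when $(\mathcal A_t)$ is the filtration of $\zeta$. Moreover,
$$a\xi=\ell\zeta+\sqrt{a^2-\ell^2}\,\zeta'.$$
Apply (2.5) to the mild equation for $v^a$. It shows that $\mathbb E[v^a\mid\mathcal A_\infty]$ solves the PAM with coefficient $\ell$ and noise $\zeta$.

For the second identity, let $\tilde Z_\Lambda$ be driven by the white noise $\Lambda^{-1}(a\xi+\sqrt{\Lambda^2-a^2}\,\xi')$. Apply (2.5) with $(\zeta,\zeta',\mathcal A_t)=(\xi,\xi',\mathcal F_t)$. It shows that $\mathbb E[\tilde Z_\Lambda\mid\mathcal F_\infty]$ solves the equation for $v^a$, so the two agree by uniqueness. The last assertion is Jensen's inequality. ∎

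### 2.4 Pathwise kernel estimates

Fix $T\ge5$ and $\eta\in(0,1)$. For admissible $a,a'$, define
$$\Xi^a_s=\sup\frac{(R^a_s+1/R^a_s)(y;t,x)}{(2+|x|+|y|)^\eta},\qquad\Delta^{a,a'}_s=\sup\frac{|\log(R^a_s/R^{a'}_s)(y;t,x)|}{(2+|x|+|y|)^\eta}.$$
The suprema are over $x,y\in\mathbb R$ and $1\le t\le T$.

**Lemma 2.** On this range $R_s^a$ has a continuous positive version. For every $k$ there are $C$ and $k'$, depending only on $k,\eta,T,\ell,\Lambda$, such that
$$\mathbb E[(\Xi_s^a)^k\mid\mathcal F_s]\le C,\qquad\|\Delta_s^{a,a'}\|_k\le C\sup_{r\in[s,s+T],\,z}\|a(r,z)-a'(r,z)\|_{k'}^{1-\eta}.$$

*Proof.* Conditioning on an event of $\mathcal F_s$ leaves the later noise white. It therefore suffices to prove unconditional bounds for $s=0$. We may assume $k>24/\eta$. Put $\delta=\sup_{r\le T,z}\|a-a'\|_{4k}$.

*One-point bounds.* Lemma 1, (F1) and (F2) show that $R^a>0$, and that $1/R^a$ has bounded moments of every order for $1\le t\le T$. Subtracting the equations (2.1) for $a$ and $a'$, and using BDG and (2.2), gives $\|R^a-R^{a'}\|_{2k}\le C\delta$.

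*Increments.* For $\nu\le\nu'$, Plancherel's identity gives
$$\int|\mathsf p_\nu(z-m)-\mathsf p_{\nu'}(z-m')|^2dz\le C\nu^{-3/4}\big(|m-m'|^{1/2}+|\nu-\nu'|^{1/4}\big).$$
Let $N\ge1$. Take two points $(y,t,x)$ and $(y',t',x')$ in $[-N,N]\times[1,T]\times[-N,N]$, with $t\le t'$ and
$$d:=|x-x'|+|y-y'|+N|t-t'|\le3.$$
For $r<t$ we have $|m-m'|\le2d$ and $0\le\nu'-\nu\le d$. Also $\int_t^{t'}(\nu')^{-1/2}dr\le Cd^{1/2}$. So the two bridge densities differ by at most $Cd^{1/8}$ in $L^2(dr\,dz)$.

By (2.1) and BDG, the increment of $R^a$ in $(t,x)$ is $O(d^{1/8})$ in every $L^j(\mathbb P)$. When only $y$ changes, the bound on the bridge densities holds for all $t\in(0,T]$ and all $x$. Then (2.2) gives the same estimate for the increment in $y$.

By Hölder's inequality, the increments of $1/R^a$ are also $O(d^{1/8})$. Those of $R^a-R^{a'}$ have $L^{2k}$ norm at most $C\min(\delta,d^{1/8})\le C\delta^{1-\eta}d^{\eta/8}$.

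*Suprema.* Cover the region by $O(N^3)$ boxes that are unit cubes in the coordinates $(y,Nt,x)$. By Kolmogorov's criterion, on each box,
$$\|\sup(R^a+1/R^a)\|_{2k}\le C,\qquad\|\sup|R^a-R^{a'}|\|_{2k}\le C\delta^{1-\eta}.$$
Now use $|\log(r/r')|\le|r-r'|(1/r+1/r')$. Taking the maximum over the boxes costs a factor $CN^{3/k}$ in $L^k$. Since $3/k<\eta$, summing over dyadic $N$ completes the proof. ∎

By continuity, for each fixed $s$, (2.3) holds simultaneously for all $t\ge s+1$ and all $x$.

**Lemma 3 (Harnack inequality).** For $s\ge0$ and $z\in\mathbb R$ there is a random variable $\mathcal H=\mathcal H_{s,z}\ge1$, with $\mathbb E[\mathcal H^k\mid\mathcal F_s]\le C(k,\ell,\Lambda)$ for all $k$, such that
$$\mathcal H^{-1}\sup_{[s+1,s+2]\times D_z}v^a\ \le\ (P_{5/2}v^a(s))(z)\ \le\ \mathcal H\inf_{[s+3,s+5]\times D_z}v^a .$$

*Proof.* By translation, take $z=0$. For $|x|\le1$,
$$\begin{aligned}G^a(s,y;s+t,x)&\le C\,\Xi_s^a\,\mathsf p_{5/2}(y)&&(1\le t\le2),\\ G^a(s,y;s+t,x)&\ge(C\,\Xi_s^a)^{-1}\mathsf p_{5/2}(y)&&(3\le t\le5),\end{aligned}\tag{2.6}$$
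because the change of variance absorbs the polynomial weight. Insert these bounds in (2.3). ∎

Note that $\mathbb P(\mathcal H>e^{\varepsilon t})$ is negligible for every $\varepsilon>0$.

**Lemma 4.** Let $\overline R_t$ and $\underline R_t$ be the supremum and infimum of $R_0^\lambda(y;t,x)$ over $x,y\in D_0$. For every real $p$, both have $p$-th moment $e^{\lambda^4g(p)t+o(t)}$.

*Proof.* Put $W_{s,t}=\iint\mathsf p_{5/2}(y)G^\lambda(s,y;t,x)\mathsf p_{5/2}(x)\,dx\,dy$. The bounds (2.6) also hold with the roles of $x$ and $y$ exchanged. Chapman–Kolmogorov therefore gives
$$\mathcal K_t^{-1}W_{3,t-3}\le G^\lambda(0,y;t,x)\le\mathcal K_tW_{1,t-1}\qquad(x,y\in D_0,\ t\ge7),$$
where every moment of $\mathcal K_t$ is bounded in $t$.

By Hölder's inequality and the continuity of $g$, such factors do not affect the moment exponents. Taking $x=y=0$ and using (F2), we find that $W_{0,t}$ has the stated exponents. The same two-sided bound transfers them to $\overline R_t$ and $\underline R_t$. ∎

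## 3. Proof of Theorem A

Let $\psi(x)=(1-|x|)_+$ and $\psi_j=\psi(\cdot-j)$, so that $\sum_{j\in\mathbb Z}\psi_j=1$.

### 3.1 Three lemmas

**Lemma 5 (doubling).** There is an integer $T_0$ such that, for each $t\ge T_0$,
$$\inf_{\rho>0}\mathbb P\big(u^{\rho\psi}(t)\ge2\rho\psi\big)>0.$$

*Proof.* The field $v=u^{\rho\psi}/\rho$ is of the form $v^a$, with initial datum $\psi$. Choose $A$, independent of $s$ and $\rho$, with $\mathbb P(\mathcal H_{s,0}>A\mid\mathcal F_s)\le\frac12$.

Let $X=(P_{5/2}v(s))(0)$, and let $X_\ell$ be the same functional of $Z_\ell^\psi$. With $\lambda=\ell$ we have $X_\ell\ge cs^{-1/2}\underline R_s$, so Lemma 4 gives $\mathbb EX_\ell^2\to\infty$. Hence, by Lemma 1, for all large $s$,
$$\mathbb E(X-2A)_+\ge \mathbb E(X_\ell-2A)_+>0.$$
By (2.4), $\mathbb EX^2\le C(s)$. Cauchy–Schwarz gives $\mathbb P(X>2A)\ge c(s)>0$, uniformly in $\rho$. Finally, Lemma 3 gives $\mathbb P(v(s+3)\ge2\psi)\ge\frac12\mathbb P(X>2A)$. ∎

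By the Markov property and comparison, there is therefore $c>0$ such that
$$\mathbb P\big(u^f(t+mT_0)\ge2^m\rho\psi_j\big)\ge c^m\,\mathbb P\big(u^f(t)\ge\rho\psi_j\big).\tag{3.1}$$

The next lemma is a substitute for linearity in the initial datum. Its proof is the function-cone argument of Cox, Fleischmann and Greven [CFG].

**Lemma 6.** $\ \mathbb E[u(t,0)\wedge1]\le\sum_{j}\mathbb E[u^{\psi_j}(t,0)\wedge1]$.

*Proof.* Let $\mathcal C$ be the class of Lipschitz functions $F$ on $[0,\infty)^d$ with $F(0)=0$ and
$$F(x+y+z)-F(x+y)\le F(x+z)-F(x)\qquad(x,y,z\ge0).$$
Taking $x=0$ shows that such functions are subadditive. By telescoping, it is enough to check the inequality when $y$ and $z$ are multiples of coordinate vectors $e_i$ and $e_j$.

The class $\mathcal C$ is preserved by composition with a nonnegative matrix. It is also preserved by the semigroup of $dX=\beta\sigma(X)dB$ acting in a single coordinate $k$:

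- If $i,j\ne k$, this is clear.
- If exactly one of $i,j$ equals $k$, it follows from the pathwise monotonicity of $X$ in its starting point.
- If $i=j=k$, it is the theorem that a one-dimensional martingale diffusion preserves concavity [Ho].

Consider the finite-difference approximation of (1.1) on $[-N,N]$, with zero boundary values:
$$dX_i=\tfrac12\epsilon^{-2}(X_{i+1}-2X_i+X_{i-1})\,dt+\epsilon^{-1/2}\sigma(X_i)\,dB_i .$$
The flow of its drift is a nonnegative matrix. By Trotter's product formula, $\mathbb E[X_0(t)\wedge1]$ is a pointwise limit of functions in $\mathcal C$. It is therefore subadditive in the initial state.

Let $f$ be compactly supported in $(-N,N)$. As $\epsilon\to0$, $X_0(t)$ converges in $L^2$ to the value at $(t,0)$ of the solution of the Dirichlet problem [G]. As $N\to\infty$, that value converges in $L^2$ to $u^f(t,0)$. This follows from Gronwall's inequality, because the Dirichlet heat kernels increase to $\mathsf p_t$.

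So $f\mapsto \mathbb E[u^f(t,0)\wedge1]$ is subadditive on compactly supported $f$. Apply this to $f_n=\sum_{|j|\le n}\psi_j$, and note that $\mathbb E|u(t,0)-u^{f_n}(t,0)|=P_t(1-f_n)(0)\to0$. ∎

**Lemma 7 (from tails to extremes).** Let $b\ge0$ and $y\in\mathbb R$. The conclusions below hold almost surely.

(a) If $\limsup t^{-1}\log \mathbb P(u(t,0)\ge e^{yt})<-b$, then $\limsup t^{-1}\log\sup_{|x|\le e^{bt}}u(t,x)\le y$.

(b) If $\limsup t^{-1}\log \mathbb P(u(t,0)\le e^{yt})<-b$, then $\liminf t^{-1}\log\inf_{|x|\le e^{bt}}u(t,x)\ge y$.

(c) If $\liminf t^{-1}\log \mathbb P(u(t,0)\ge e^{yt})>-b$, then $\liminf t^{-1}\log\sup_{|x|\le e^{bt}}u(t,x)\ge y$.

*Proof.* By Borel–Cantelli, almost surely $\max_{|j|\le e^{b(n+3)}}\mathcal H_{n-1,j}=e^{o(n)}$. So, uniformly over these integers $j$,
$$\sup_{[n,n+1]\times D_j}u\le e^{o(n)}\inf_{[n+2,n+3]\times D_j}u.\tag{3.2}$$
Parts (a) and (b) now follow from spatial stationarity, a union bound over integer points, and Borel–Cantelli.

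For (c) we localize, as in [CJK]. Let $\hat u$ be the solution started from $1$ with the noise switched off outside $[-N,N]$. Put $\varphi(t)=\sup_x\mathbb E|u-\hat u|^2(t,x)/\cosh x$. We have $\mathbb Eu(r,z)^2\le Ce^{Cr}$ and $\mathbf 1_{|z|>N}\le2e^{-N}\cosh z$. The Itô isometry then gives
$$\varphi(t)\le C\int_0^t(t-r)^{-1/2}e^{(t-r)/4}\big(\varphi(r)+e^{Cr-N}\big)dr .$$
Hence $\varphi(t)\le Ce^{Ct-N}$.

Take $N=n^2$ and the points $x_i=3n^2i\in[0,e^{bn}]$. The values $u(n,x_i)$ differ by negligible $L^2$ errors from independent variables $U_i$. By hypothesis there is $b'<b$ with $\mathbb P(U_i\ge e^{yn}/2)\ge e^{-b'n}$ for large $n$. There are $e^{bn-o(n)}$ points. So Borel–Cantelli shows that, for all large $n$, some $u(n,x_i)\ge e^{yn}/4$. Now apply (3.2). ∎

### 3.2 The constant $\kappa$

Let $Q(n)=\sup_{j\in\mathbb Z}\mathbb P(u^\psi(n)\ge\psi_j)$. The Markov property and comparison give $Q(n+m)\ge Q(n)Q(m)$. By Lemma 5, $Q(n)>0$ for $n\ge T_0$. Fekete's lemma therefore gives $\kappa\in[0,\infty)$ with
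$$e^{-\kappa n-o(n)}\le Q(n)\le e^{-\kappa n}.\tag{3.3}$$
We show that this $\kappa$ is the limit in Theorem A.

*Lower bound.* By Lemma 3 with $s=0$, there is $\rho>0$ with $\mathbb P(u(r)\ge\rho\psi_j)\ge\frac12$ for all $r\in[3,4]$ and all $j$. By (3.1), there are then $t_1,c>0$ with $\mathbb P(u(r)\ge\psi_j)\ge c$ for $r\in[t_1,t_1+1]$ and all $j$. For such $r$, the Markov property gives $\mathbb P(u(r+n)\ge\psi)\ge cQ(n)$. Thus
$$\mathbb P(u(t)\ge\psi)\ge e^{-\kappa t-o(t)}.\tag{3.4}$$
On the other hand, Lemma 1 and (F3) give
$$\mathbb P(u(t,0)\ge1)\le \mathbb Eu(t,0)^{p_*}\le \mathbb EZ_\ell(t,0)^{p_*}=e^{-c_*\ell^4t+o(t)}.$$
Hence $\kappa\ge c_*\ell^4>0$.

*Upper bound.* Fix $\varepsilon>0$, and suppose $\sup_{[n,n+1]\times D_j}u^\psi\ge e^{-\varepsilon n}$. By Lemma 3, $u^\psi(n+2)\ge e^{-2\varepsilon n}\psi_j$ off an event of negligible probability. Apply (3.1) with $m=\lceil2\varepsilon n/\log2\rceil$, and then (3.3). For large $n$, uniformly in $j$, this gives
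$$\mathbb P\Big(\sup_{[n,n+1]\times D_j}u^\psi\ge e^{-\varepsilon n}\Big)\le e^{-(\kappa-C\varepsilon)n}.\tag{3.5}$$

The total mass $M_t=\int u^\psi(t,x)dx$ is a continuous nonnegative martingale. By Lemma 3,
$$\sum_{|j|>n^2}\mathbb E\sup_{[n,n+1]\times D_j}u^\psi\le C\sum_{|j|>n^2}P_{n+3/2}\psi(j),$$
which is negligible. Combine this with (3.5) for $|j|\le n^2$, and let $\varepsilon\downarrow0$. For each fixed $\delta>0$ we get
$$\mathbb P\Big(\sup_{[n,n+1]}M\ge\delta\Big)\le e^{-\kappa n+o(n)}.$$
Since $\kappa>0$, it follows that $M_t\to0$ almost surely. Optional stopping then gives
$$\mathbb E[M_n\wedge1]=\mathbb P\Big(\sup_{s\ge n}M_s\ge1\Big)\le e^{-\kappa n+o(n)}.$$

Let $n=\lfloor t\rfloor-1$. Since $\mathsf p_{t-n}\le1$, we have $\mathbb E[u^\psi(t,j)\mid\mathcal F_n]\le M_n$. Lemma 6 and Jensen's inequality give
$$\mathbb E[u(t,0)\wedge1]\le(2t^2+1)\,\mathbb E[M_n\wedge1]+\sum_{|j|>t^2}P_t\psi(j)\le e^{-\kappa t+o(t)}.$$
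Together with (3.4), this proves
$$\mathbb E[u(t,0)\wedge1]=e^{-\kappa t+o(t)}.\tag{3.6}$$
By Lemma 1, $\mathbb E[u(t,0)\wedge1]\ge \mathbb E[Z_\Lambda(t,0)\wedge1]\ge \mathbb P(Z_\Lambda(t,0)\ge1)$. So (F3) gives $\kappa\le c_*\Lambda^4$.

### 3.3 The length of the valley

Let $b<\kappa$ and $b-\kappa<y<0$. By (3.6) and Markov's inequality, $\mathbb P(u(t,0)\ge e^{yt})\le e^{-(\kappa+y)t+o(t)}$. Lemma 7(a) now gives the last assertion of Theorem A. In particular, $L_h(t)\ge e^{bt}$ eventually.

Let $b>\kappa$. For small $y>0$, (3.4) and (3.1) with $m=\lceil yt/\log 2\rceil$ give
$$\mathbb P(u(t,0)\ge e^{yt})\ge e^{-(\kappa+Cy)t-o(t)}.$$
Choose $y$ with $\kappa+Cy<b$. By Lemma 7(c), $\sup_{|x|\le e^{bt}}u(t,x)\to\infty$. So $L_h(t)\le e^{bt}$ eventually. This proves Theorem A. ∎

For later use, note that (3.6), Lemma 3 and a union bound give, for each $\delta>0$,
$$\mathbb P\Big(\sup_{|x|\le t}u(t,x)>\delta\Big)\le e^{-\kappa t+o(t)}.\tag{3.7}$$

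## 4. Proof of Theorem B

In this section $\Xi$ and $\Delta$ are defined with time horizon $5$ and a small $\eta>0$.

**Lemma 8.** Let $v^a$ and $v^{a'}$ start from the same $f\le K$. There is a deterministic $t_0(K)$ with the following property. Suppose $t\ge t_0$, $|x|\le t$, $P_tf(x)\ge e^{-t^2}$, and $\Xi_n^a,\Xi_n^{a'}\le t$ for all integers $0\le n\le t$. Then
$$|\log v^a(t,x)-\log v^{a'}(t,x)|\le1+(2+2t^2)^\eta\sum_{n\le t}\Delta_n^{a,a'} .$$

*Proof.* Put $N=\lfloor t\rfloor$, $t_n=n$ for $n<N$, and $t_N=t$. All the steps $t_{n+1}-t_n$ lie in $[1,2)$. Let $B$ be an auxiliary Brownian motion run backward from $B_t=x$, with expectation $\mathbf E$. Iterating (2.3) gives
$$v^a(t,x)=\mathbf E[f(B_0)\Pi^a],\qquad\Pi^a=\prod_{n<N}R^a_n(B_{t_n};t_{n+1}-t_n,B_{t_{n+1}}).$$
Let $B^*=\max_{s\le t}|B_s|$. By hypothesis, both $\Pi^a$ and $1/\Pi^a$ are at most $(t(2+2B^*))^t$.

The event $\{B^*>t^2\}$ has probability at most $e^{-ct^3}$. By Cauchy–Schwarz, it contributes at most $Ke^{Ct\log t-ct^3/2}$ to $v^a(t,x)$. Its complement contributes at least
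$$e^{-Ct\log t}\big(e^{-t^2}-Ke^{-ct^3}\big).$$
So for $t\ge t_0$ the event $\{B^*\le t^2\}$ carries at least half of $v^a(t,x)$. The same holds for $a'$. On this event,
$$|\log(\Pi^a/\Pi^{a'})|\le(2+2t^2)^\eta\sum_{n\le t}\Delta_n^{a,a'},$$
and the lemma follows. ∎

*Proof of Theorem B(i).* Take $a=\sigma(u^f)/u^f$ and $a'\equiv\lambda_0$. By Lemma 1 and (F3),
$$\mathbb Eu^f(r,z)^{1/2}\le K^{1/2}\,\mathbb EZ_\ell(r,0)^{1/2}\le Ce^{-cr}.$$
Hence $\mathbb P(u^f(r,z)>e^{-cr})\le Ce^{-cr/2}$. With (1.3), this gives $\|a(r,z)-\lambda_0\|_{k}\le C_k(1+r)^{-\alpha}$ for every $k$. By Lemma 2,
$$\|\Delta_n^{a,a'}\|_k\le C_k(1+n)^{-\alpha(1-\eta)}.$$
Taking $k>1/\eta$ and summing $k$-th moments shows that
$$\Gamma=\sup_{n\ge0}(1+n)^{-\eta}\Big(\Xi_n^a+\Xi_n^{a'}+(1+n)^{\alpha(1-\eta)}\Delta_n^{a,a'}\Big)$$
is bounded in $L^k$, uniformly over $f\le K$.

Once $t\ge t_0$ and $\Gamma(1+t)^\eta\le t$, Lemma 8 bounds the difference of the logarithms by $1+C\Gamma t^{1-\alpha+4\eta}$. Choose $\eta<\varepsilon/4$. Then $\tau_f$ can be taken to be a fixed increasing function of $\Gamma$. ∎

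*Proof of Theorem B(ii).* Choose $\varepsilon$ with $1-\alpha+\varepsilon<1/3$. On a compact set of rescaled variables, time is of order $T$ and space is $O(T^{2/3})$. There the heat flow of $f_T$ is at least $e^{-CT^{1/3}}$. Also $f_T\le1$.

By (i), $\log u^{f_T}-\log Z_{\lambda_0}^{f_T}=o(T^{1/3})$ in probability, uniformly on that set. The convergence now follows from (F4). The case $\mathfrak h_0=0$ gives the GOE limit.

If $f$ has compact support, then $Z^f_{\lambda_0}(t,0)/\int f$ lies between the infimum and supremum of $G^{\lambda_0}(0,y;t,0)$ over $y\in\operatorname{supp}f$. This set shrinks to $\{0\}$ under the scaling. So (F4) and (i) give the GUE limit. ∎

## 5. Proof of Theorem C

### 5.1 Linearization over a fixed time

**Lemma 9.** Let $\lambda\in[\ell,\Lambda]$, and suppose $|\sigma(z)-\lambda z|\le c_0+c_1z+c_2z^2$ with $c_i\ge0$. Then, for $t\le T$,
$$\|u^f(t,x)-Z_\lambda^f(t,x)\|_k\le C(k,T,\Lambda)\,P_t(c_0+c_1f+c_2f^2)(x).$$

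*Proof.* We may assume $c_1>0$ and $f\not\equiv0$. Put $w=c_0+c_1f+c_2f^2$. By (2.4) and Jensen's inequality,
$$\|(\sigma(u^f)-\lambda u^f)(r,z)\|_k\le CP_rw(z).$$
Writing $\mathsf p_{t-r}(x-z)\mathsf p_r(z-y)=\mathsf p_t(x-y)\mathsf q^{y;t,x}(r,z)$ and using Minkowski's inequality,
$$\int\mathsf p_{t-r}(x-z)^2(P_rw(z))^2dz\le(4\pi\nu)^{-1/2}(P_tw(x))^2 .$$
The function $\varphi(t)=\sup_x\|u^f(t,x)-Z_\lambda^f(t,x)\|_k^2/(P_tw(x))^2$ is bounded, by (2.4). By BDG, it satisfies the hypothesis of (2.2) with constants depending only on $k,T,\Lambda$. ∎

If $\lambda=\lambda_0$, the hypothesis holds with $c_0=0$, any $c_1>0$, and a suitable $c_2$. If $\lambda=\lambda_\infty$, it holds with $c_2=0$, any $c_1>0$, and a suitable $c_0$.

For $T\ge1$, put
$$Y_T^\rho=\rho^{-1}\inf_{D_0}u^{\rho\psi}(T),\qquad Y_T=\inf_{D_0}Z_\lambda^\psi(T).$$
We claim that
$$Y_T^\rho\to Y_T\text{ in probability,}\qquad \mathbb E(Y_T^\rho)^p\to \mathbb EY_T^p\quad(p\in\mathbb R),\tag{5.1}$$
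as $\rho\to0$ when $\lambda=\lambda_0$, and as $\rho\to\infty$ when $\lambda=\lambda_\infty$. Indeed, Lemma 9 gives pointwise $L^2$ convergence of $u^{\rho\psi}(T)/\rho$. The increment bounds in the proof of Lemma 2 give tightness in $C(D_0)$. The bounds on $\Xi$ give uniform integrability.

Since $cT^{-1/2}\underline R_T\le Y_T\le\overline R_T$, Lemma 4 gives
$$\mathbb EY_T^p=e^{\lambda^4g(p)T+o(T)}\qquad(p\in\mathbb R).\tag{5.2}$$

### 5.2 Lower bounds

**Proposition 10.** Suppose that either $\lambda=\lambda_0$ and $0<p\le p_*$, or $\lambda=\lambda_\infty$ and $p\ge p_*$. Put $s=\lambda^4g'(p)$ and $J=ps-\lambda^4g(p)$. For $\theta\in[0,1]$ and $y<\theta s$,
$$\liminf_{t\to\infty}t^{-1}\log \mathbb P(u(t,0)\ge e^{yt})\ge-(1-\theta)\kappa-\theta J .$$

*Proof.* By continuity we may assume $\theta<1$. Fix $\varepsilon>0$. Since $g$ is differentiable on $\mathbb R$, (5.2) and the Gärtner–Ellis theorem give $\mathbb P(Y_T>e^{sT})\ge2e^{-(J+\varepsilon)T}$ for some large $T$. By (5.1),
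$$\mathbb P\big(u^{\rho\psi}(T)\ge\rho e^{sT}\psi\big)\ge e^{-(J+\varepsilon)T}.\tag{5.3}$$
For a suitable $\rho_0$, this holds for all $\rho\le\rho_0$ in the first case, where $s\le0$. It holds for all $\rho\ge\rho_0$ in the second case, where $s\ge0$. In both cases, (5.3) can therefore be iterated indefinitely from $\rho_0$.

Let $n=\lfloor\theta t/T\rfloor$. By (3.4) and (3.1),
$$\mathbb P(u(t-nT)\ge\rho_0\psi)\ge e^{-(1-\theta)\kappa t-o(t)}.$$
Now apply (5.3) $n$ times, using the Markov property and comparison. The final height $\rho_0e^{snT}$ exceeds $e^{yt}$ for large $t$. Let $\varepsilon\downarrow0$. ∎

Take $p=p_*$ and $\theta=1$, so that $s=0$ and $J=c_*\lambda^4$. Comparing with (3.6) and letting $y\uparrow0$ gives
$$\kappa\le c_*\lambda_0^4,\qquad\kappa\le c_*\lambda_\infty^4,\tag{5.4}$$
whenever the respective limit exists.

### 5.3 Upper bounds

**Proposition 11.**

(a) If $\lambda_0$ exists and $0<p<1$, then $\limsup t^{-1}\log \mathbb E[(u(t,0)\wedge1)^p]\le\max\{\lambda_0^4g(p),-\kappa\}$.

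(b) If $\lambda_\infty$ exists and $p>0$, then $\limsup t^{-1}\log \mathbb E[u(t,0)^p;\,u(t,0)\ge1]\le\max\{\lambda_\infty^4g(p),-\kappa\}$.

(c) If $\lambda_0$ exists, $q>0$ and $f\not\equiv0$, then $\limsup t^{-1}\log \mathbb Eu^f(t,0)^{-q}\le q\lambda_0^4/24$.

*Proof of (a) and (b).* Fix $T\ge1$ and $\varepsilon>0$. In case (a), put $\lambda=\lambda_0$ and $F=u(t)\wedge\delta$, with $\delta\in(0,1)$ chosen below. In case (b), put $\lambda=\lambda_\infty$ and $F=(u(t)-1)_+$. Define
$$m_j(t)=\int_j^{j+1}F,\qquad X=\int_0^1P_TF,\qquad\mathcal Z=\int_0^1\!\!\int G^\lambda(t,y;t+T,x)F(y)\,dy\,dx .$$

*Step 1: a one-step inequality.* We claim that for large $t$ there are $W,V\ge0$ with
$$m_0(t+T)\le\mathcal Z+\varepsilon XW+V,\qquad \mathbb E[W^p\mid\mathcal F_t]\le1,\qquad \mathbb EV^p\le e^{-(\kappa-\varepsilon)t}.\tag{5.5}$$

In case (a), let $\tilde u\le u$ be the solution of (1.1) restarted at time $t$ from $F$. Apply Lemma 9 conditionally on $\mathcal F_t$, with $c_0=0$. Since $F^2\le\delta F$, we can choose $c_1$ small, and then $\delta$ small, so that
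$$\int_0^1\tilde u(t+T)\le\mathcal Z+\varepsilon XW,\qquad \mathbb E[W^2\mid\mathcal F_t]\le1.$$
Take $V=\int_0^1[(u-\tilde u)(t+T,x)\wedge\delta]\,dx$. Then the inequality in (5.5) holds, $V\le1$, and
$$\mathbb E[V\mid\mathcal F_t]\le\int_0^1P_T(u(t)-\delta)_+ .$$
Let $A=\{\sup_{|y|\le t}u(t,y)>\delta\}$. Since $\mathbb Eu=1$, we have $\mathbb E[V;A^c]\le\int_0^1\int_{|y|>t}\mathsf p_T(x-y)\,dy\,dx$, which is negligible. By (3.7), $\mathbb P(A)\le e^{-\kappa t+o(t)}$. This proves (5.5) in case (a).

In case (b), choose $k>\max(p,2)$ with $\kappa p/k<\varepsilon$. Apply Lemma 9 conditionally, with initial datum $u(t)$, $c_2=0$ and $c_1$ small. Since $0\le u(t)-F\le1$, we obtain a constant $C'$ with
$$\int_0^1u(t+T)\le\mathcal Z+(\varepsilon X+C')W,\qquad \mathbb E[W^k\mid\mathcal F_t]\le1 .$$
Now $m_0(t+T)=0$ off the event $A=\{\sup_{[0,1]}u(t+T)>1\}$. So we may take $V=C'W\mathbf 1_A$. By Hölder's inequality, $\mathbb EV^p\le (C')^p\,\mathbb P(A)^{1-p/k}$, and (3.7) gives (5.5).

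*Step 2: iteration.* For $U\ge0$ write $[U]=(\mathbb EU^p)^{1/(p\vee1)}$. This functional is subadditive, and it is multiplicative on independent factors.

Let $\pi_j$ and $S_j$ be the suprema of $\mathsf p_T(x-y)$ and $R_t^\lambda(y;T,x)$, respectively, over $x\in[0,1]$ and $y\in[j,j+1]$. Then
$$X\le\sum_j\pi_jm_j(t),\qquad\mathcal Z\le\sum_j\pi_jS_jm_j(t).$$
By (F1), $S_j$ is independent of $\mathcal F_t$ and $[S_j]\le[\overline R_T]$. By stationarity, $[m_j(t)]=[m_0(t)]$. Also $\sum_j\pi_j^{p\wedge1}\le C\sqrt T$.

If $\varepsilon$ is so small that $\varepsilon^{p\wedge1}\le[\overline R_T]$, then (5.5) gives, for large $t$,
$$[m_0(t+T)]\le2C\sqrt T\,[\overline R_T]\,[m_0(t)]+e^{-(\kappa-\varepsilon)t/(p\vee1)}.$$
Iterate this inequality and use Lemma 4. We obtain
$$\limsup_{t\to\infty}t^{-1}\log \mathbb Em_0(t)^p\le\max\{\lambda^4g(p)+o_T(1),\,-\kappa+\varepsilon\},\tag{5.6}$$
where $o_T(1)\to0$ as $T\to\infty$.

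*Step 3: point values.* By Lemma 3, $u(t,0)\le\mathcal H^2\inf_{D_0}u(t+2)$. In cases (a) and (b) respectively, this gives
$$u(t,0)\wedge1\le\delta^{-1}\mathcal H^2m_0(t+2),\qquad u(t,0)\mathbf 1_{u(t,0)\ge1}\le\mathcal H^2\big(m_0(t+2)+\mathbf 1_{u(t,0)\ge1}\big).$$
Apply Hölder's inequality, then (3.7) and (5.6) with an exponent $\tilde p$ slightly larger than $p$. Let $\varepsilon\downarrow0$, then $T\to\infty$, and finally $\tilde p\downarrow p$.

*Proof of (c).* Fix $T\ge1$. By (5.1), there is $\delta>0$ with $\mathbb E(Y_T^\rho)^{-q}\le2\,\mathbb EY_T^{-q}$ for all $\rho\le\delta$. Let $\mu(t)=\delta\wedge\inf_{D_0}u^f(t)$. Since $u^f(t)\ge\mu(t)\psi$, the Markov property and comparison give
$$\mathbb E\mu(t+T)^{-q}\le\delta^{-q}+2\,\mathbb EY_T^{-q}\;\mathbb E\mu(t)^{-q}.$$
By Lemma 2, $\mathbb E\mu(t)^{-q}$ is bounded on $[1,T+1]$. Iterate, use (5.2), and let $T\to\infty$. ∎

### 5.4 Conclusion

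The bounds on $\kappa$ in Theorem C are (5.4).

*Part (i).* By Proposition 11(c), $\mathbb P(u(t,0)\le e^{yt})$ is negligible for every $y<-\lambda_0^4/24$. Lemma 7(b) gives the lower bounds.

Let $-\lambda_0^4/24<y<0$. Proposition 11(a) with small $p$ shows that $\mathbb P(u(t,0)\ge e^{yt})$ decays exponentially. By Lemma 7(a), for some $b>0$,
$$\limsup_{t\to\infty} t^{-1}\log\sup_{|x|\le e^{bt}}u(t,x)\le y.\tag{5.7}$$
This gives the upper bounds.

Now let $f$ decay faster than every power, and put $K=\sup f$. Then $u^f\le u^K$. The field $u^K/K$ solves (1.1) from $1$ with coefficient $\sigma(Kz)/K$, which has the same $\lambda_0$. So (5.7) holds for $u^f$, with some $b>0$. Outside that window, Lemma 3 gives
$$\mathbb E\sup_{t\in[n,n+1]}\ \sup_{|x|>e^{bn}}u^f(t,x)\le C\sum_{|j|\ge e^{bn}}P_{n+3/2}f(j),$$
which is negligible. Borel–Cantelli gives the upper bound for $\sup_xu^f(t,x)$. The lower bound follows from Proposition 11(c), Lemma 3 and Borel–Cantelli.

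*Part (ii).* The upper bound follows from $u^p\le1+u^p\mathbf 1_{u\ge1}$ and Proposition 11(b), since $g(p)\ge0$. For the lower bound, use Proposition 10 with $\theta=1$ and let $y\uparrow s$. This gives the exponent $ps-J=\lambda_\infty^4g(p)$.

*Part (iii).* By (5.4), both branches of $\gamma$ equal $-\kappa$ at $p_*$. The left branch is convex and nonincreasing, and the right branch is convex and nondecreasing. So $\gamma$ is convex. It satisfies $\gamma'(0)=-\lambda_0^4/24$, $\gamma'(p_*)=0$ and $\gamma'(\infty)=\infty$.

For $p>0$ we have
$$u^p\le(u\wedge1)^{p\wedge p_*}+u^{p\vee p_*}\mathbf 1_{u\ge1}.$$
Proposition 11 and (5.4) therefore give $\limsup t^{-1}\log \mathbb Eu(t,0)^p\le\gamma(p)$. Markov's inequality gives the upper bound on the tail.

For the lower bounds, let $p>0$ and let $y$ be a subgradient of $\gamma$ at $p$. Take $\lambda,s,J$ as in Proposition 10. Since $\gamma$ is a maximum of two functions, $y=\theta s$ for some $\theta\in[0,1]$ such that

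- $\gamma(p)=\lambda^4g(p)$ if $\theta>0$;
- $\gamma(p)=-\kappa$ if $\theta<1$.

At $p=p_*$ we take $\theta=0$. It follows that
$$(1-\theta)\kappa+\theta J=py-\gamma(p)=I(y).$$
By Proposition 10, $\mathbb P(u(t,0)\ge e^{\tilde yt})\ge e^{-I(y)t-o(t)}$ for every $\tilde y<y$. This gives the matching lower bound for the $p$-th moment. Every $y>-\lambda_0^4/24$ is a subgradient at some $p>0$, and $I$ is continuous, so it also gives the lower bound on the tail.

For $p<0$, the upper bound on the moment is Proposition 11(c), and the lower bound follows from part (i).

Finally, $I$ is an increasing bijection from $[-\lambda_0^4/24,\infty)$ onto $[0,\infty)$, and its inverse is $\Phi$. Lemma 7(a) and (c) give the formula for the supremum when $b>0$. For $b=0$, use Lemma 7(a) and part (i). This proves Theorem C. ∎

## 6. Two complements

**The threshold $2/3$ cannot be lowered.** Let $0<\alpha<2/3$ and
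$$\sigma(z)=z\big(1+[\log(e+1/z)]^{-\alpha}\big).$$
We claim that $t^{-1/3}(\log u(t,0)+t/24)\to-\infty$ in probability.

By Proposition 11(c) and Lemma 2, there is $A$ with $\mathbb P(u(r,z)\le e^{-At})\le Ce^{-t}$ for $1\le r\le t+5$. Let $a=\sigma(u)/u$ and $a'=a\vee\lambda_t$, where $\lambda_t=1+ct^{-\alpha}$ and $c>0$ is small. Then $\|a-a'\|_k\le Ce^{-t/k}$ on that time interval. Lemmas 2 and 8 give
$$\log u(t,0)-\log v^{a'}(t,0)=O_{\mathbb P}(t^{2\eta}).$$
Apply Lemma 1 with $\lambda_t$ in place of $\ell$. It shows that $v^{a'}(t,0)/\tilde Z_{\lambda_t}(t,0)$ has mean one. Taking $\eta<1/6$ and using (F4) and scaling,
$$\log u(t,0)\le-\lambda_t^4t/24+O_{\mathbb P}(t^{1/3}).$$
The claim follows because $t^{1-\alpha}\gg t^{1/3}$.

**The constant $\kappa$ is not determined by $\lambda_0$ and $\lambda_\infty$.** Let $\ell<\Lambda$. Choose Lipschitz functions $\sigma_n$ satisfying (1.2), equal to $\ell z$ on $[1/n,n]$ and to $\Lambda z$ outside $[1/(2n),2n]$. Then $\lambda_0=\lambda_\infty=\Lambda$ for every $n$, and $|\sigma_n(z)-\ell z|\le\Lambda(1+z^2)/n$.

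By Lemma 9 with $\lambda=\ell$, and the argument for (5.1), $\liminf_nQ_{\sigma_n}(T)\ge \mathbb P(Y_T>1)$ for each integer $T$. By (5.2) and the Gärtner–Ellis theorem, $\mathbb P(Y_T>1)=e^{-c_*\ell^4T+o(T)}$. Now (3.3) and Theorem A give $\kappa(\sigma_n)\to c_*\ell^4$. On the other hand, $\sigma(z)=\Lambda z$ has the same two limits and $\kappa=c_*\Lambda^4$.

The fluctuations of $\log u$ remain open when $\sigma(z)/z$ has no limit at $0$.

## References

[ACQ] G. Amir, I. Corwin, J. Quastel, Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions, *Comm. Pure Appl. Math.* 64 (2011).

[AJRS] T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Seppäläinen, The Green's function of the parabolic Anderson model and the continuum directed polymer, arXiv:2208.11255.

[C] X. Chen, Precise intermittency for the parabolic Anderson equation with an (1+1)-dimensional time–space white noise, *Ann. Inst. H. Poincaré Probab. Statist.* 51 (2015).

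[CCKK] L. Chen, M. Cranston, D. Khoshnevisan, K. Kim, Dissipation and high disorder, *Ann. Probab.* 45 (2017).

[CFG] J. T. Cox, K. Fleischmann, A. Greven, Comparison of interacting diffusions and an application to their ergodic theory, *Probab. Theory Related Fields* 105 (1996).

[CG] I. Corwin, P. Ghosal, Lower tail of the KPZ equation, *Duke Math. J.* 169 (2020).

[CJK] D. Conus, M. Joseph, D. Khoshnevisan, On the chaotic character of the stochastic heat equation, before the onset of intermittency, *Ann. Probab.* 41 (2013).

[CK] L. Chen, K. Kim, Stochastic comparisons for stochastic heat equation, *Electron. J. Probab.* 25 (2020).

[CQR] I. Corwin, J. Quastel, D. Remenik, Continuum statistics of the Airy₂ process, *Comm. Math. Phys.* 317 (2013).

[DOV] D. Dauvergne, J. Ortmann, B. Virág, The directed landscape, *Acta Math.* 229 (2022).

[DT] S. Das, L.-C. Tsai, Fractional moments of the stochastic heat equation, *Ann. Inst. H. Poincaré Probab. Statist.* 57 (2021).

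[FK] M. Foondun, D. Khoshnevisan, Intermittence and nonlinear parabolic stochastic partial differential equations, *Electron. J. Probab.* 14 (2009).

[G] I. Gyöngy, Lattice approximations for stochastic quasi-linear parabolic partial differential equations driven by space-time white noise I, *Potential Anal.* 9 (1998).

[GL] P. Ghosal, Y. Lin, Lyapunov exponents of the SHE for general initial data, arXiv:2007.06505.

[GY] P. Ghosal, J. Yi, Fractal geometry of the valleys of the parabolic Anderson equation, arXiv:2108.03810.

[Ha] B. Hajek, Mean stochastic comparison of diffusions, *Z. Wahrsch. Verw. Gebiete* 68 (1985).

[Ho] D. Hobson, Volatility misspecification, option pricing and superreplication via coupling, *Ann. Appl. Probab.* 8 (1998).

[J] K. Johansson, Discrete polynuclear growth and determinantal processes, *Comm. Math. Phys.* 242 (2003).

[JKM] M. Joseph, D. Khoshnevisan, C. Mueller, Strong invariance and noise-comparison principles for some parabolic stochastic PDEs, *Ann. Probab.* 45 (2017); arXiv:1404.6911.

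[KKM] D. Khoshnevisan, K. Kim, C. Mueller, On the valleys of the stochastic heat equation, *Ann. Appl. Probab.* 34 (2024); arXiv:2211.02795.

[KKMS] D. Khoshnevisan, K. Kim, C. Mueller, S.-Y. Shiu, Dissipation in parabolic SPDEs, *J. Stat. Phys.* 179 (2020).

[KKX] D. Khoshnevisan, K. Kim, Y. Xiao, A macroscopic multifractal analysis of parabolic stochastic PDEs, *Comm. Math. Phys.* 360 (2018).

[M] C. Mueller, On the support of solutions to the heat equation with noise, *Stochastics Stochastics Rep.* 37 (1991).

[MQR] K. Matetski, J. Quastel, D. Remenik, The KPZ fixed point, *Acta Math.* 227 (2021).

[QS] J. Quastel, S. Sarkar, Convergence of exclusion processes and the KPZ equation to the KPZ fixed point, *J. Amer. Math. Soc.* 36 (2023).

[S] T. Shiga, Two contrasting properties of solutions for one-dimensional stochastic partial differential equations, *Canad. J. Math.* 46 (1994).

[V] B. Virág, The heat and the landscape I, arXiv:2008.07241.

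[W] X. Wu, The KPZ equation and the directed landscape, arXiv:2301.00547.
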